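\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}
\usepackage[unicode,pdfborder={0 0 0},final]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rr}{rr}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\F{\mathbb F}
\def\cO{\mathcal O}
\def\cM{\mathcal M}
\def\cI{\mathcal I}
\def\cT{\mathcal T}
\def\km{\mathfrak m}
\def\kp{\mathfrak p}
\def\kg{\mathfrak g}

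\begin{document}

\title{Stein spaces and their absolute Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a connected normal Stein space of dimension at least two is determined, up to complex conjugation, by the absolute Galois group of its field of meromorphic functions, and even by the mod $\ell$ Galois cohomology of this field in degrees one and two. These are the Stein analogues of the Neukirch--Uchida theorem and of Bogomolov's conjecture.
\end{abstract}
\maketitle

\section*{Introduction}

How much of a Stein space can be read from algebraic data? By theorems of Forster \cite{For67} and Benoist \cite{Ben24a}, a Stein space $S$ is determined, functorially, by the abstract $\C$-algebra $\cO(S)$. If $S$ is connected and normal, Iss'sa \cite{Iss66} has shown that the field $\cM(S)$ of meromorphic functions is enough. The Galois cohomology of such fields, and the \'etale cohomology of $\cO(S)$, have recently been related to the topology of $S$ in \cite{Ben23,Ben24b,Ben26}.

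Our main theorem states that one may forget the field and keep only its absolute Galois group $G_S$. This group sees not only the topology of $S$, but its whole complex structure. We call \emph{$\pm$biholomorphism} a map which is either biholomorphic or antibiholomorphic. Such a map $\phi:S\to S'$ induces a field isomorphism $\phi^*:\cM(S')\to\cM(S)$, given by $f\mapsto f\circ\phi$ or by $f\mapsto\overline{f\circ\phi}$.

\begin{thm}[Theorem \ref{galois}]
\label{main1}
Let $S$ and $S'$ be connected normal Stein spaces of dimension $\geq 2$. Every isomorphism of profinite groups $G_S\to G_{S'}$ is induced, up to an inner automorphism, by a unique $\pm$biholomorphism $S\to S'$.
\end{thm}

For instance, the outer automorphism group of $G_{\C^2}$ is the group of holomorphic and antiholomorphic automorphisms of $\C^2$, and the ball and the bidisc have nonisomorphic Galois groups. The theorem also holds for maximal pro-$\ell$ quotients. We deduce it from a statement that uses much less information. Fix a prime number $\ell$. If $F$ is a field containing $\C$, we identify $F^*/\ell$ with $H^1(F,\F_\ell)$, and we let $(a,b)\in H^2(F,\F_\ell)$ be the cup product.

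\begin{thm}[Theorem \ref{modl}]
\label{main2}
Let $S$ and $S'$ be connected normal Stein spaces of dimension $\geq 2$. Let $\theta:\cM(S')^*/\ell\to\cM(S)^*/\ell$ be a group isomorphism such that
\begin{equation}
\label{compat}
(a,b)=0\iff(\theta a,\theta b)=0.
\end{equation}
Then $\theta=c\cdot\phi^*$ for a unique $c\in\F_\ell^*$ and a unique $\pm$biholomorphism $\phi:S\to S'$.
\end{thm}

No continuity is assumed. In particular, the graded ring $H^*(\cM(S),\F_\ell)$ determines $S$ up to $\pm$biholomorphism. So does the Witt ring of $\cM(S)$, since the quotients $I/I^2$ and $I^2/I^3$ of powers of its fundamental ideal compute the cup product for $\ell=2$.

The model for Theorem \ref{main1} is the theorem of Neukirch and Uchida on number fields \cite{Neu69,Uch76}, extended by Pop to finitely generated fields \cite{Pop94}. Bogomolov \cite{Bog91} conjectured a variant for function fields of dimension $\geq2$ over algebraically closed fields. It was proven over $\overline{\F}_p$ by Bogomolov--Tschinkel \cite{BT08} and Pop \cite{Pop12}. Proofs in general, including a mod $\ell$ version of the same shape as Theorem \ref{main2}, are given in the recent preprints \cite{OAI26a,OAI26b}. These results concern finitely generated extensions and do not apply to $\cM(S)$, which has uncountable transcendence degree. We know of no earlier result of this kind for Stein spaces.

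From the algebraic theory, we borrow the detection of valuations by commuting characters. The difficulty specific to $\cM(S)$ is that it has a great many valuations that live at infinity in $S$ (see \cite{All63} in dimension one), which must be told apart from the geometric ones. We first extend the key lemma of \cite{Iss66} to arbitrary valuations, using the uniformization of elliptic curves by $\C^*$ (Proposition \ref{isssa}). An automatic continuity argument based on infinite products then matches one point of $S$ with one point of $S'$, and we propagate this matching along curves. The outcome is a bijection $S\to S'$ that preserves analytic subsets, to which the next theorem applies.

\begin{thm}[Theorem \ref{zariski}]
\label{main3}
A bijection between connected normal Stein spaces of dimension $\geq2$ that is a homeomorphism for the analytic Zariski topologies is a $\pm$biholomorphism.
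\end{thm}

This is a Stein counterpart of the reconstruction theorems of Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS23}, with a different proof. Its second half is a local statement on homeomorphisms preserving analytic sets, a question we have seen attributed to Ghys. We give a full argument for this step but claim no priority for it.

Theorem \ref{main1} is optimal: all open Riemann surfaces have the same Galois group, and open homomorphisms of Galois groups need not come from maps (see Proposition \ref{optimal}). Our arguments neither use nor determine the cohomological dimension of $\cM(S)$.

Section \ref{s1} recalls the valuation theory that we need, and Section \ref{s2} applies it to $\cM(S)$. The bijection $S\to S'$ is constructed in Section \ref{s3}. We prove Theorem \ref{main3} in Section \ref{s4}, and Theorems \ref{main1} and \ref{main2} in Section \ref{s5}.

\section{Tools from valuation theory}
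\label{s1}

Let $F$ be a field containing $\C$. A \emph{character} is an element of $\kg(F):=\Hom(F^*,\F_\ell)$, a space that we endow with the topology of pointwise convergence. Two characters $\chi$ and $\psi$ \emph{commute} if $\chi(a)\psi(b)=\chi(b)\psi(a)$ whenever $(a,b)=0$. By the Merkurjev--Suslin theorem \cite{MS82}, it is equivalent to require this for $b=1-a$. We let $C(\Phi)$ denote the centralizer of a set $\Phi$ of characters.

Valuations are Krull valuations, \emph{possibly nontrivial on $\C$}. We write $\cO_v$, $\km_v$, $\Gamma_v$, $Fv$ and $\rr(v)$ for the ring, the maximal ideal, the value group, the residue field and the rational rank of $v$. If $u$ is a coarsening of $v$, then $v$ induces a valuation $v/u$ on $Fu$, and we write $v=u\circ(v/u)$. Let $I_v\subset D_v$ be the spaces of characters that vanish on $\cO_v^*$ and on $1+\km_v$ respectively. Then $I_v$ is dual to $\Gamma_v/\ell$, one has $D_v/I_v=\kg(Fv)$, and a direct check shows that $I_v$ commutes with $D_v$. If $v_1$ and $v_2$ are incomparable, with finest common coarsening $w$, the approximation theorem in $Fw$ gives $\cO_w^*=(1+\km_{v_1})(1+\km_{v_2})$. Therefore
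\begin{equation}
\label{approx}
D_{v_1}\cap D_{v_2}\subset I_w.
\end{equation}

A character is \emph{valuative} if it belongs to some $I_v$. The next result comes from the theories of rigid elements and of commuting pairs \cite{AEJ87,Efr99,BT02}. In this form, it is \cite[Theorem 1\,(1)]{Top17} with $n=N=1$.

\begin{thm}
\label{pairs}
Every commutative two-dimensional subspace of $\kg(F)$ contains a nonzero valuative character.
\end{thm}

The following consequences are standard (see \cite{Top17,Pop10}). We include the short proofs.

\begin{lem}
\label{local}
\begin{enumerate}[(i)]
\item If $\chi$ is valuative, there is a coarsest valuation $v_\chi$ with $\chi\in I_{v_\chi}$. For $x\in F$, the condition $x\in\km_{v_\chi}$ is open on the set of valuative characters.
\item If $\chi$ is valuative, then $C(\chi)=D_{v_\chi}$.
\item Valuative characters $\chi,\psi$ commute if and only if $v_\chi,v_\psi$ are comparable.
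\item The set of valuative characters is closed, and contains all characters whose centralizer is not commutative.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\chi\in I_v$. After coarsening $v$, we may assume that $\chi$ vanishes on no nonzero convex subgroup of $\Gamma_v$. Then, if $0\neq x\in\km_v$ and $\chi(x)=0$, there exists $y$ with $0<v(y)<v(x)$ and $\chi(y)\neq0$. As $x=(x+y)-y$, the ideal $\km_v$ is additively generated by the $y$ such that $\chi(y)\neq 0$ and $\chi(1+y)=0$. This proves (i).

If $\psi\in C(\chi)$, then $\psi(1-y)=0$ for all $y\in\km_v$ with $\chi(y)\ne0$. With $x$ and $y$ as above, one has $(1-x)(1-y)=1-y'$ with $v(y')=v(y)$, so $\psi(1-x)=0$. This proves (ii). Assertion (iii) follows from (ii), \eqref{approx} and the minimality of $v_\chi$.

If characters $\chi_i\in I_{v_i}$ converge to $\chi$ along an ultrafilter, then $\chi$ vanishes on the units of the valuation ring $\{x\mid v_i(x)\geq0\text{ for almost all }i\}$. Finally, assume that $\chi$ is not valuative and that $\psi_1,\psi_2\in C(\chi)$ do not commute. By Theorem \ref{pairs}, we can make the $\psi_i$ valuative by adding multiples of $\chi$. Then (ii), (iii) and \eqref{approx} show that $\chi$ is valuative, a contradiction.
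\end{proof}

Let $\Phi$ be a finite-dimensional commutative space of valuative characters. We let $v_\Phi$ be the finest of the $v_\chi$ for $\chi\in\Phi$. It is the coarsest valuation with $\Phi\subset I_{v_\Phi}$, and
\begin{equation}
\label{centralizer}
C(\Phi)=D_{v_\Phi}.
\end{equation}
If $\Gamma_v$ is finitely generated, then $v_{I_v}=v$. By Theorem \ref{pairs} and Lemma \ref{local}\,(iii), the valuative elements of any commutative subspace form a subspace of codimension $\leq1$.

We let $\cI\subset\kg(F)$ be the closure of the set of characters whose centralizer is not commutative. It consists of valuative characters, and it only depends on the group $F^*/\ell$ and on the relation $(a,b)=0$.

We will also use Abhyankar's theorem \cite[Theorem 1]{Abh56}. If $u$ dominates a noetherian local domain $R$ with fraction field $F$ and residue field $k$, then
\begin{equation}
\label{abh}
\rr(u)+\trdeg(Fu/k)\leq\dim R.
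\end{equation}
In case of equality, the group $\Gamma_u$ and the extension $Fu/k$ are finitely generated.

\section{Valuations of meromorphic function fields}
\label{s2}

Let $S$ be a connected normal Stein space of dimension $n\geq1$. Set $A:=\cO(S)$ and $K:=\cM(S)$, the fraction field of $A$. A \emph{subvariety} is an irreducible closed analytic subset $W\subset S$. We write $\kp_W$ for its ideal and $A_W$ for the localization of $A$ at $\kp_W$. For a point $p$, we write $\km_p$ and $A_p$. We use the following standard consequences of Cartan's theorems (see \cite{For67} and \cite[V]{GR79}).

\begin{enumerate}[(A)]
\item A finitely generated ideal of $A$ is the space of sections of the ideal sheaf it generates, and hence is closed. The ideals $\km_p$ are finitely generated. An ideal with no zero in $S$ is dense.
\item A prime ideal of $A$ that has a zero in $S$ is of the form $\kp_W$. The ring $A_W$ is noetherian and normal, of dimension $\codim W$, with residue field $\cM(W)$. The completions of $A_p$ and $\cO_{S,p}$ coincide.
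\item The finite extensions of $K$ are the fields $\cM(T)$, for $T$ a connected normal Stein space which is finite and surjective over $S$ (see \cite[\S1.5]{Ben23}).
\end{enumerate}

The rings $A_W$ are moreover excellent, so Hironaka's theorems \cite{Hir64} apply to them. Indeed, a proper injective map $S\to\C^N$ that is an immersion at $p$ presents $A_p$ as a quotient of the corresponding local ring of $\C^N$, which is excellent by \cite[Theorem 102]{Mat80}.

We say that a valuation $u$ of $K$ is \emph{Abhyankar along $W$} if it dominates $A_W$ with equality in \eqref{abh}. A coarsening $u_1$ of such a $u$ is Abhyankar along some $W_1\supset W$: apply \eqref{abh} to $u_1$ and to the restriction of $u/u_1$ to $\cM(W_1)$, and add the two inequalities. For any $W$, a saturated chain of primes and the Krull--Akizuki theorem yield a valuation that is Abhyankar along $W$, with value group $\Z^{\codim W}$. In the same way, it can be refined, for each $p\in W$, to a valuation of rational rank $n$ that dominates $A_p$.

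Let now $v$ be any valuation of $K$. Let $v^\flat$ be its coarsening with ring $\cO_v[A]$. The \emph{center} of $v$ is the prime ideal
$$\kp_v:=A\cap\km_{v^\flat}=\{a\in A\mid v(ah)>0\text{ for all }h\in A\}.$$
It can only grow when $v$ is refined. We write $\kp_\chi$ and $\kp_\Phi$ for the centers of $v_\chi$ and $v_\Phi$.

\begin{prop}
\label{isssa}
If $a\in A\setminus\kp_v$, then $v(a)$ is divisible in $\Gamma_v$ by all positive integers. In particular, the characters in $I_v$ vanish on $A\setminus\kp_v$.
\end{prop}

\begin{proof}
Choose $h\in A$ with $v(ah)\leq0$. If $v(a)>0$, then $v(h)<0$ and $v(a)=v(ah)-v(h)$. It is therefore enough to treat functions with $v(a)<0$. The case of constants is trivial. Otherwise, restricting $v$ along $a^*:\cM(\C)\to K$, we may assume that $S=\C$ and that $a=z$ is the coordinate.

Fix $m\geq2$ and suppose that $v(z)\notin m\Gamma_v$. Let $L:=\cM(\C^*)$, with coordinate $w$, and let $L_1\subset L$ be the field of functions of $y:=w^m$. View $L_1$ as a quadratic extension of $K$ by $z=y+y^{-1}$. Any extension of $v$ to $L_1$ satisfies $v(y)=\pm v(z)$, and both signs occur, so these extensions have value group $\Gamma_v$. Extend $v$ to $L$. As $v(w)\notin\Gamma_v$, the cyclic extension $L/L_1$ has nontrivial inertia. So there is an $m$-th root of unity $\zeta\neq1$ such that $w\mapsto\zeta w$ preserves $v$ and acts trivially on $Lv$.

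The residue field of $\cO_v\cap\C$ is algebraically closed. Choose an elliptic curve $E$ over this ring whose special fiber has a point of order $m$ (in positive residue characteristic, lift an ordinary curve). As $E[m]$ is finite and flat, this point lifts to a point $t\in E(\C)$ of order $m$. There is a holomorphic homomorphism $\C^*\to E(\C)$ that maps $\mu_m$ isomorphically onto $\langle t\rangle$. It defines a point of $E(L)$, which $w\mapsto\zeta w$ translates by a nonzero element of $\langle t\rangle$. This element therefore has trivial reduction in $E(Lv)$, which is absurd.
\end{proof}

\begin{cor}
\label{rank}
If $\kp_v=\kp_W$, then $\dim I_v\leq\codim W$. In case of equality, $v^\flat$ is Abhyankar along $W$. If moreover $W$ is a point, then $\cO_v^*\subset\C^*(1+\km_v)$ and $D_v=I_v$.
\end{cor}

\begin{proof}
Set $\bar v:=v/v^\flat$. By Proposition \ref{isssa}, the group $\Gamma_{\bar v}$ contains the divisible hull of $\bar v(\cM(W)^*)$. The dimension inequality for the extension $Kv^\flat/\cM(W)$ gives
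$$\dim I_{\bar v}+\trdeg(Kv/\cM(W)\bar v)\leq\trdeg(Kv^\flat/\cM(W)).$$
Since $\dim I_v=\dim I_{v^\flat}+\dim I_{\bar v}$, the first two claims follow from \eqref{abh}. In case of equality, $Kv$ is algebraic over $\cM(W)\bar v$, which is algebraically closed if $W$ is a point.
\end{proof}

\emph{In the rest of this section, we assume that $n\geq2$.} A \emph{flag} is an $n$-dimensional commutative subspace $\Phi\subset\kg(K)$ contained in $\cI$. It is \emph{centered at $p\in S$} if $\kp_\Phi=\km_p$. In this case $\Phi=I_{v_\Phi}$, by Corollary \ref{rank}.

Here are the basic examples. A \emph{model} at $p$ is a projective birational morphism $X\to\Spec(A_p)$, with $X$ regular, whose closed fiber is a simple normal crossing divisor. Let $x\in X$ be a closed point, with regular parameters $t_1,\dots,t_n$, so $\widehat\cO_{X,x}=\C[[t_1,\dots,t_n]]$. Let $\prec$ be an \emph{order}, by which we mean a total group ordering of $\Z^n$ for which $\N^n$ is nonnegative. Taking the least exponent in a power series defines a \emph{monomial valuation} $v_\prec$ of $K$. Similarly, each $\omega\in\Z^n_{>0}$ defines a discrete valuation $v_\omega$, whose residue field is a rational function field in $n-1$ variables. All these valuations dominate $A_p$. For $a\in K^*$, the value $v_\prec(a)$ only depends on the signs of finitely many vectors of $\Z^n$. Recall also that finitely many vectors that are positive for $\prec$ are positive on a nonempty open cone of weights $\omega$.

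\begin{lem}
\label{monomial}
Let $v$ be a valuation of rational rank $n$ that dominates $A_p$. Then $v$ is monomial on any sufficiently blown up model, for parameters that include equations of the components of the closed fiber through its center. Moreover, $I_v$ is a flag centered at $p$.
\end{lem}

\begin{proof}
Choose $n$ elements of $K^*$ with independent values, and a model on which their divisors and the closed fiber together have simple normal crossings. At the center $x$ of $v$, they are units times monomials in suitable parameters. Hence $x$ is closed and the $v(t_i)$ are independent. Every element of $\cO_{X,x}$ is a finite sum of distinct monomials with unit coefficients, so $v=v_\prec$ for some $\prec$.

Let $\lambda\circ v_\prec$ be an element of $I_v$, with $\lambda\in\F_\ell^n$. On a given finite subset of $K^*$, one has $v_\omega=\omega\cdot v_\prec$ for all integral $\omega$ in some open cone, and we may choose $\omega\equiv\lambda$ mod $\ell$. The centralizer of $v_\omega$ mod $\ell$ contains $D_{v_\omega}$. This space is not commutative, because a coordinate $y$ of the residue field and $1-y$ are independent modulo $\ell$-th powers. Thus $I_v\subset\cI$.
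\end{proof}

In particular, $I_u\subset\cI$ whenever $u$ is Abhyankar along a point, or is the valuation $\ord_P$ attached to a prime divisor $P\subset S$. We also write $\ord_P$ for its reduction mod $\ell$.

\begin{lem}
\label{open}
Topologize the set of flags by the convergence of bases. The flags centered at a given point $p$ form an open and closed subset.
\end{lem}

\begin{proof}
Let $\Phi$ be centered at $p$, and set $v:=v_\Phi$. Let $f\neq0$ be one of finitely many generators of $\km_p$. As $v^\flat(f)$ is a nonzero element of a finitely generated group, we can write $v(f)=\ell^ev(y)$ with $v(y)\notin\ell\Gamma_v$. By Corollary \ref{rank}, $f=cy^{\ell^e}(1+x)$ with $c\in\C^*$ and $x\in\km_v$. If $\Psi$ is a flag close to $\Phi$, then $\Psi$ does not vanish on $y$, and $x\in\km_{v_\Psi}$ by Lemma \ref{local}\,(i). So $v_\Psi(f)$ is not divisible by $\ell^{e+1}$, and $f\in\kp_\Psi$ by Proposition \ref{isssa}. Hence $\kp_\Psi=\km_p$.

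Let now $\Phi$ be a limit of flags $\Psi$ centered at $p$. If some $f\in\kp_\Phi$ satisfied $f(p)=1$, both $f$ and $f-1$ would lie in $\km_{v_\Psi}$ for $\Psi$ close to $\Phi$. Hence $\kp_\Phi\subset\km_p$, and equality follows from (B) and Corollary \ref{rank}.
\end{proof}

The last two lemmas will serve to control unramified classes.

\begin{lem}
\label{loop}
Let $Z\subsetneq S$ be a closed analytic subset containing $S_\sing$, and let $\gamma$ be a loop in $S\setminus Z$. There exists $z\in A$ such that, for all small $c\in\C$, the loop $\gamma$ is freely homotopic in $S\setminus Z$ to a loop along which $z=c$ and $dz\neq0$.
\end{lem}

\begin{proof}
Choose $g=(g_1,g_2):S\to\C^2$ generically submersive. By general position, we may assume that $g$ is submersive along $\gamma$. Every loop uniformly close to $g\circ\gamma$ then lifts to a loop close to $\gamma$. Approximate $g\circ\gamma$ by the restriction to the unit circle of a nonconstant pair of Laurent polynomials. Its image lies in an irreducible plane curve $\{Q=0\}$, and avoids the singular points of this curve after a small change of radius. Then $z:=Q(g_1,g_2)$ works for $c=0$. It works for small $c$ by the same lifting argument.
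\end{proof}

\begin{lem}
\label{unram}
Let $v$ be a valuation of $K$. Assume that some $a\in K^*$ whose divisor is divisible by $\ell$ satisfies $v(a)\notin\ell\Gamma_v$. Then $D_v$ vanishes on every nonzero $f\in A$ that is equal to $1$ on $S_\sing$.
\end{lem}

\begin{proof}
The sheaf of meromorphic functions $x$ such that $ax^\ell$ is holomorphic is coherent, and invertible on $S_\reg$. By induction on the dimension of the base locus, finitely many nonzero global sections $x_i$ generate it on $S_\reg$. The $ax_i^\ell$ belong to $\kp_v$ by Proposition \ref{isssa}, and they define a subspace $T$ supported on $S_\sing$. The function $f-1$ is locally nilpotent on $T$, so $f|_T$ has a logarithm, which lifts to some $g\in A$. By (A), $fe^{-g}\in1+\kp_v\subset1+\km_v$. As $e^g$ is an $\ell$-th power, the lemma follows.
\end{proof}

\section{Recovering points and analytic subsets}
\label{s3}

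In this section, $S$ and $S'$ are connected normal Stein spaces of dimensions $n,n'\geq2$, and $\theta$ is an isomorphism satisfying \eqref{compat}. We use $\theta$ to identify $K^*/\ell$ with $K'^*/\ell$, and $\kg(K)$ with $\kg(K')$. Centralizers and the set $\cI$ are then the same on both sides. A finite-dimensional commutative subspace $\Phi\subset\cI$ gives rise to a valuation $v_\Phi$ of $K$ and to a valuation $v'_\Phi$ of $K'$, with centers $\kp_\Phi\subset A$ and $\kp'_\Phi\subset A'$. Every statement below also holds with $S$ and $S'$ exchanged.

\begin{thm}
\label{points}
There is a bijection $\phi:S\to S'$ such that $Z\subset S$ is closed analytic if and only if so is $\phi(Z)$. For each prime divisor $P\subset S$, the set $\phi(P)$ is a prime divisor and the characters $\ord_P$ and $\ord_{\phi(P)}$ are proportional.
\end{thm}

We first distinguish projective residue fields from Stein ones.

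\begin{lem}
\label{sine}
Let $w$ be a valuation of $K$ that is Abhyankar along a point. If $w':=v'_{I_w}$ is Abhyankar along a subvariety $W'\subset S'$, then $W'$ is a point.
\end{lem}

\begin{proof}
Assume that $\dim W'>0$. Choose $h\in A'$ unbounded on $W'$, and distinct numbers $c_j\to\infty$ such that $h-c_j$ has a simple zero at a smooth point of $W'$. The $h-c_j$ are independent in $\cM(W')^*/\ell$. They span an infinite-dimensional subspace of $(K'w')^*/\ell$, since $K'w'$ is finitely generated over $\cM(W')$. By \eqref{centralizer}, $D_w=D_{w'}$, and one has $I_w\subset I_{w'}$. The $h-c_j$ therefore define classes $b_j\in(Kw)^*/\ell$ that span an infinite-dimensional subspace.

Write $Kw=\C(E)$ with $E$ smooth and projective. Only finitely many classes in $\C(E)^*/\ell$ have trivial divisor mod $\ell$. So, for infinitely many $j$, there is a prime divisor $P_j\subset E$ with $\ord_{P_j}(b_j)\neq0$ in $\F_\ell$. For each prime divisor $P\subset E$, lift $\ord_P$ to a character $\psi_P\in I_{w\circ\ord_P}\subset\cI$. By Proposition \ref{isssa}, $h-c_j\in\kp'_{\psi_{P_j}}$. In particular, the $P_j$ are distinct.

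Let $\Theta$ be an entire function with simple zeros at the $c_j$. The function $\Theta(h)/(h-c_j)$ is congruent to a nonzero constant modulo $h-c_j$, so $\psi_{P_j}(\Theta(h))=\psi_{P_j}(h-c_j)\neq0$. The $w'$-unit $\Theta(h)$ thus defines a class in $\C(E)^*/\ell$ whose divisor has infinite support. This is absurd.
\end{proof}

The next proposition is the heart of the proof.

\begin{prop}
\label{first}
One has $n=n'$, and some flag is centered both at a point of $S$ and at a point of $S'$.
\end{prop}

\begin{proof}
\emph{Step 1: a family of divisors.} Choose $f\in A$ that is equal to $1$ on $S_\sing$ and has a simple zero at a smooth point. Represent its class by $f'\in A'$. As $f'$ is not an $\ell$-th power and $S'$ is normal, its $\ell$-th root has nontrivial monodromy along some loop in $S'_\reg\setminus\{f'=0\}$. Lemma \ref{loop} gives $z\in A'$ and, for all small $c$, a prime divisor $P'_c\subset S'$ along which $z-c$ vanishes to order one, and on which $f'$ is neither zero nor an $\ell$-th power.

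Represent the class of $z-c$ by $a_c\in A$, and set $v:=v_{\ord_{P'_c}}$. Then $v(a_c)\notin\ell\Gamma_v$, and $D_v=C(\ord_{P'_c})$ does not vanish on $f$. By Lemma \ref{unram}, there is a prime divisor $P_c\subset S$ along which the order of $a_c$ is prime to $\ell$. The $P_c$ are distinct, since $z-c\in\kp'_{\ord_{P_c}}$.

\emph{Step 2: automatic continuity.} Fix a countable basis of open sets of $S$, and let $(U_j)_{j\geq1}$ be those of its members that meet $P_c$ for uncountably many $c$. Choose distinct $c_j$ and points $p_j\in U_j\cap P_{c_j}$ at which both $S$ and the zero set of $a_{c_j}$ are smooth. The closure of the set of the $p_j$ contains all but countably many of the $P_c$. Hence no nonzero element of $A$ vanishes at all the $p_j$.

Let $\chi_j\in\cI$ be the order of vanishing at $p_j$, taken mod $\ell$. Then $\chi_j(z-c_j)\neq0$, so $z-c_j\in\kp'_{\chi_j}$. Set $w_j:=(v'_{\chi_j})^\flat$ and
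$$J_j:=\{b\in A'\mid w_j(b)>w_j(z-c_j)\}.$$
We claim that one of the ideals $J_j$ has a zero in $S'$. If not, they are all dense by (A). Choose a polynomial $Q_j$ with $Q_j(c_j)\neq0$ such that $(z-c_j)Q_j(z)-1$ is divisible by $\prod_{i<j}(z-c_i)$. For $b_j\in J_j$, set
$$g_j:=b_j+(1-b_j)(z-c_j)Q_j(z)=1+(1-b_j)\big((z-c_j)Q_j(z)-1\big).$$
Neither $1-b_j$ nor $Q_j(z)$ lies in $\kp'_{\chi_j}$. The first expression therefore shows that $\chi_j(g_j)=\chi_j(z-c_j)\neq0$. The second shows that $g_j\equiv1$ modulo $z-c_i$ for $i<j$. It also shows that, if the $b_j$ are close enough to $1$, then $g:=\prod_jg_j^{e_j}$ converges for all choices of $e_j\in\{0,1\}$. Choose the $e_j$ inductively so that $\chi_j(\prod_{i\leq j}g_i^{e_i})\neq0$. As principal ideals are closed, $\prod_{i>j}g_i^{e_i}\equiv1$ modulo $z-c_j$, so $\chi_j$ vanishes on this product. Hence $\chi_j(g)\neq0$ for all $j$. A representative in $A$ of the class of $g$ then vanishes at all the $p_j$, a contradiction.

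Fix $j$ such that $J_j$ has a zero, and write $p:=p_j$ and $\chi:=\chi_j$. The radical of $(z-c_j)\km_{w_j}$ is a nonzero prime ideal of $\cO_{w_j}$, whose trace on $A'$ is the radical of $J_j$. By (B), it defines a nontrivial coarsening $u$ of $v'_\chi$ that dominates $A'_{W'}$ for some subvariety $W'\subset S'$.

\emph{Step 3: the valuation $u$ is Abhyankar along $W'$.} Let $t_1,\dots,t_n\in A$ be local coordinates at $p$. Let $\Phi$ be the flag attached to the monomial valuation in the $t_i$ for an order that refines the total degree. It contains $\chi$. For $k=1,2$, let $\cT_k$ consist of $t_k$ and of the $t_k+g$, where $g$ runs over finitely many generators of $\km_p^2$. There exist $\psi_1,\psi_2\in\Phi$ such that $\psi_i$ takes the value $\delta_{ik}$ on $\cT_k$. We claim:
\begin{itemize}
\item[$(*)$] a commutative subspace $\Psi$ containing two characters that agree with $\psi_1$ and $\psi_2$ on $\cT_1\cup\cT_2$ has dimension $\leq n$.
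\end{itemize}
We may assume that $\Psi$ is finite-dimensional. Its elements that are valuative for $K$ form a subspace $\Psi_0$ of codimension $\leq1$. One of them is therefore nonzero on all of $\cT_1$ or on all of $\cT_2$, so $\kp_{\Psi_0}=\km_p$ by Proposition \ref{isssa}. By Corollary \ref{rank}, $\dim\Psi_0\leq n$, and in case of equality $\Psi\subset C(\Psi_0)=\Psi_0$. This proves $(*)$.

Set $\rho:=\dim I_u$ and $\tau:=\trdeg(K'u/\cM(W'))$. The valuation $v'_\Phi$ refines $u$, and $\bar v:=v'_\Phi/u$ satisfies $\dim I_{\bar v}\geq n-\rho$. By resolution of singularities, $u$ dominates a regular local ring $B$ of a projective birational $A'_{W'}$-scheme with the following properties.
\begin{itemize}
\item The residue field $\kappa\subset K'u$ of $B$ has transcendence degree $\tau$ over $\cM(W')$, and $\dim\bar v(\kappa^*)/\ell\geq n-\rho$.
\item Fixed representatives in $K'$ of the classes of the elements of $\cT_1\cup\cT_2$ are units times monomials in regular parameters $y_1,\dots,y_s$ of $B$.
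\end{itemize}
The dimension formula gives $s=\codim W'-\tau$. Compose the lexicographic valuation attached to the $y_i$, whose residue field is $\kappa$, with $\bar v|_\kappa$. We get a valuation $\tilde v$ of $K'$ with value group $\Z^s\oplus\bar v(\kappa^*)$. Every element of $\Phi$ agrees on $B^*$ and on the $y_i$ with an element of $I_{\tilde v}$. Hence $(*)$ applies to $I_{\tilde v}$, whose dimension is $\geq s+n-\rho$. We deduce that $\rho\geq s$, that is, $\rho+\tau\geq\codim W'$. As $\rho\leq\rr(u)$, equality holds in \eqref{abh}.

\emph{Step 4: conclusion.} Since $u$ is nontrivial and $\Gamma_u$ is finitely generated, $I_u\neq0$. This space lies in $I_{v'_\chi}$, and hence centralizes $C(\chi)$. Let $w$ be the order of vanishing at $p$, so $C(\chi)=D_w$ and $Kw=\C(\mathbb P^{n-1})$. If $P\subset\mathbb P^{n-1}$ is a prime divisor, a character that centralizes $D_w$ lies in $C(I_{w\circ\ord_P})=D_{w\circ\ord_P}$. Using two such divisors and \eqref{approx}, we see that it lies in $I_w=\F_\ell\chi$. Thus $I_u=\F_\ell\chi$, and $u=v'_\chi$.

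By Lemma \ref{sine}, $W'$ is a point $p'$. So $\kp'_\Phi=\km_{p'}$, and $n\leq n'$ by Corollary \ref{rank}. By symmetry, $n=n'$.
\end{proof}

The flags of $S$ and of $S'$ are now the same. We say that $p\in S$ and $p'\in S'$ are \emph{matched} if some flag is centered at both.

\begin{prop}
\label{allflags}
If $p$ and $p'$ are matched, every flag centered at $p$ is centered at $p'$.
\end{prop}

\begin{proof}
Call a flag centered at $p$ \emph{good} if it is centered at $p'$.

(a) \emph{Let $\Phi_1$ and $\Phi_2$ be flags such that $v_{\Phi_1}$ and $v_{\Phi_2}$ refine a valuation $w$ dominating $A_p$. If $\Phi_1$ is good, so is $\Phi_2$.} Indeed, $w$ coarsens $v_{\Phi_1}^\flat$, so it is Abhyankar along $p$. One has $I_w\subset\Phi_1\cap\Phi_2$, so $w':=v'_{I_w}$ coarsens both $v'_{\Phi_i}$. If $w'$ refines $(v'_{\Phi_1})^\flat$, its center is $\km_{p'}$. If not, it coarsens $(v'_{\Phi_1})^\flat$, so it is Abhyankar along some $W'\ni p'$, and its center is again $\km_{p'}$ by Lemma \ref{sine}. In both cases, $\kp'_{\Phi_2}=\km_{p'}$.

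(b) \emph{Fix a closed point of a model at $p$, and parameters at this point. Then the flags $I_{v_\prec}$ are all good, or none of them is.} The orders form a closed subset of $\{\pm\}^{\Z^n\setminus\{0\}}$, and $I_{v_\prec}$ depends continuously on $\prec$. By Lemma \ref{open} applied to $S'$ and by compactness, whether $I_{v_\prec}$ is good only depends on the signs of finitely many nonzero vectors of $\Z^n$. The hyperplanes orthogonal to these vectors cut $\R^n_{>0}$ into chambers, and each order has the sign pattern of one chamber. A wall between two chambers contains some $\omega\in\Z_{>0}^n$. The sign patterns of both chambers are realized by orders that refine the weight $\omega$, and the associated valuations refine $v_\omega$. By (a), the two chambers give the same answer. Since any two chambers are joined by a sequence of adjacent ones, (b) follows.

Consider now two flags $\Phi_1$ and $\Phi_2$ centered at $p$. The residue field of $v^\flat_{\Phi_i}$ is finitely generated over $\C$, so $v^\flat_{\Phi_i}$ can be refined to a valuation of rational rank $n$ dominating $A_p$. By (a) and Lemma \ref{monomial}, we may assume that both flags are monomial on the same model $X$. Let $E$ be a component of the closed fiber. By (a), the flags whose valuations refine $\ord_E$ are all good, or none is. At each closed point of $E$, and for parameters that include an equation of $E$, some lexicographic order gives such a flag. By (b), the answer for $E$ is the answer for all monomial flags with these parameters. In particular, components that meet give the same answer. The closed fiber is connected because $A_p$ is normal, so $\Phi_1$ is good if and only if $\Phi_2$ is.
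\end{proof}

It follows that a point is matched with at most one point.

\begin{prop}
\label{curves}
Every point of $S$ is matched with a point of $S'$.
\end{prop}

\begin{proof}
Let $W\subset S$ be an irreducible curve containing a point $p$ that is matched with $p'$. We show that all points of $W$ are matched. Let $u$ be Abhyankar along $W$, with value group $\Z^{n-1}$. By (C), $Ku=\cM(Y)$ for an open Riemann surface $Y$ with a finite surjective map $\pi:Y\to W$. Each $y\in Y$ gives a flag $\Phi_y:=I_{u\circ\ord_y}$ that contains $I_u$ and is centered at $\pi(y)$.

Set $u':=v'_{I_u}$. It coarsens all the $v'_{\Phi_y}$. Taking $y$ above $p$, we see that $\kp_{u'}=\kp_{W'}$ for some $W'\ni p'$, and $\dim W'\leq1$ by Corollary \ref{rank}. If $W'$ were a point, all the $\Phi_y$ would be centered at $p'$, hence at $p$ by Proposition \ref{allflags}, which is false. So $W'$ is a curve, and $u'$ coarsens $(v'_{\Phi_y})^\flat$ for $y$ above $p$. Therefore $u'$ is Abhyankar along $W'$, with $I_{u'}=I_u$, and $K'u'=\cM(Y')$ for an open Riemann surface $Y'$ finite over $W'$. As $D_u=D_{u'}$, we get an identification $\cM(Y)^*/\ell=\cM(Y')^*/\ell$. Since $v'_{\Phi_y}$ refines $u'$, the character $\ord_y$ is valuative for $\cM(Y')$. In the same way, the points $y'\in Y'$ give flags $\Phi_{y'}$, and $\ord_{y'}$ is valuative for $\cM(Y)$.

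Fix $y\in Y$. Choose $b\in\cO(Y)$ with divisor $y$, and represent its class by $b'\in\cO(Y')$. The valuative character $\ord_y$ does not vanish on $b'$. By Proposition \ref{isssa}, $b'$ is not a unit times an $\ell$-th power. By the Weierstrass theorem, there exists $y'\in Y'$ with $\ord_{y'}(b')\neq0$ in $\F_\ell$. By Proposition \ref{isssa} again, the center of $\ord_{y'}$ in $\cO(Y)$ is the maximal ideal $(b)$, and $\ord_{y'}$ vanishes outside this ideal. So $\ord_{y'}$ is proportional to $\ord_y$. Hence $\Phi_y=\Phi_{y'}$, and $\pi(y)$ is matched.

Finally, any $q\in S$ is joined to all nearby points by irreducible curves. To see this, choose $S\to\C^n$ finite at $q$, and take components of inverse images of lines through the image of $q$. The set of matched points is thus open and closed, and it is nonempty by Proposition \ref{first}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{points}]
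By Propositions \ref{allflags} and \ref{curves} and by symmetry, matching defines a bijection $\phi:S\to S'$. Let $W\subset S$ be a subvariety, and let $u$ be Abhyankar along $W$ with value group $\Z^{\codim W}$. For each $q\in W$, some flag centered at $q$ contains $I_u$, so $\kp'_{I_u}\subset\km_{\phi(q)}$. Thus $\kp'_{I_u}=\kp_{W'}$ for a subvariety $W'\supset\phi(W)$, and $\dim W'\leq\dim W$ by Corollary \ref{rank}. Likewise, $\phi^{-1}(W')$ lies in a subvariety of dimension $\leq\dim W'$, which must be $W$. So $\phi(W)=W'$ and $\dim W'=\dim W$. If $W$ is a divisor, the character $\ord_W$ vanishes on the units of the discrete valuation ring $A'_{W'}$, and hence is proportional to $\ord_{W'}$.

It remains to show that $\phi$ preserves local finiteness. Let $(q_j)$ be a sequence of distinct points of $S$ with no accumulation point. Choose $h\in A$ with $h(q_j)=j$, a component $P_j\ni q_j$ of $\{h=j\}$, and $a\in A$ vanishing to order one along all the $P_j$. A representative in $A'$ of the class of $a$ vanishes on all the $\phi(P_j)$. These divisors therefore form a locally finite family, and $(\phi(q_j))$ has no accumulation point. So inverse images by $\phi$ of compact sets are relatively compact, and $\phi$ preserves locally finite unions of subvarieties. The same holds for $\phi^{-1}$.
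\end{proof}

\section{Bijections preserving analytic subsets}
\label{s4}

\begin{thm}
\label{zariski}
Let $\phi:S\to S'$ be a bijection between connected normal Stein spaces of dimension $\geq2$, such that $Z\subset S$ is closed analytic if and only if so is $\phi(Z)$. Then $\phi$ is a $\pm$biholomorphism.
\end{thm}

The map $\phi$ preserves subvarieties, and also their dimensions, which are lengths of chains. In particular, $S$ and $S'$ have the same dimension $n$. It preserves relative compactness too, since a subset is relatively compact if and only if it contains no countably infinite closed analytic set.

\begin{lem}
\label{continuous}
The map $\phi$ is a homeomorphism for the usual topologies.
\end{lem}

\begin{proof}
By symmetry, it suffices to prove continuity. If it fails, there is a sequence $p_j\to p$ such that $\phi(p_j)\to q\neq\phi(p)$. Choose $f\in\cO(S)$ with $f(p)=0$ and $f(\phi^{-1}(q))=1$. Consider the hypersurfaces $H_j:=\phi(\{f=f(p_j)\})$, which we may assume do not contain $q$. Choose $h\in\cO(S')$ vanishing on $\phi(\{f=0\})$, with $h(q)=1$.

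By jet interpolation, there exist $g_1,\dots,g_n\in\cO(S')$ vanishing at $q$ such that $y:=(g_1,\log h-g_2,g_3,\dots,g_n)$ is finite at $q$. Let $U$ be a relatively compact neighborhood of $q$ that $y$ maps properly onto a ball $B$ centered at $0$, with $y^{-1}(0)=\{q\}$. Write $y(H_j\cap U)=\{F_j=0\}$ with $F_j\in\cO(B)$, so $F_j(0)\neq0$.

For $\lambda\in\C$, the closed analytic set $Z_\lambda:=\{h=e^{g_2+\lambda g_1}\}$ does not meet $\phi(\{f=0\})$. As $\phi^{-1}(Z_\lambda)$ is closed and $\phi^{-1}(U)$ is relatively compact, $|f\circ\phi^{-1}|$ is bounded below by a positive constant on $Z_\lambda\cap U$. Hence, for $j$ large depending on $\lambda$, the function $F_j$ has no zero on the hyperplane $\{y_2=\lambda y_1\}$. For fixed $j$, this is a closed condition on $\lambda$, by Hurwitz's theorem. By Baire's theorem, there exist $\lambda_0\in\C$ and $\varepsilon>0$ such that, for all large $j$, the function $F_j$ has no zero in the open cone $\{|y_2-\lambda_0y_1|<\varepsilon|y_1|\}$.

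Let $\Delta\subset B$ be a small closed disc centered at $0$ in the line spanned by $(1,\lambda_0,0,\dots,0)$. For large $j$, the function $F_j$ has no zero on $\Delta$. The boundaries of the small translates of $\Delta$ stay in the cone. By the argument principle, $F_j$ has no zero in a neighborhood of $0$ that is independent of $j$. This contradicts $F_j(y(\phi(p_j)))=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zariski}]
By normality and symmetry, it suffices to show that $\phi$ is holomorphic or antiholomorphic on the connected open set $S_\reg\cap\phi^{-1}(S'_\reg)$. We work in a small ball $B$ of this set, in coordinates that belong to $\cO(S)$. Affine subspaces of $B$ are open in closed analytic subsets of $S$, so their images are analytic in $\phi(B)$. Fix a point of $B$, and take it as the origin.

\emph{Step 1: transversality.} Let $e$ be a vector and let $\alpha$ be a linear form with $\alpha(e)\neq0$. The curve germ $\phi(\C e)$ is homeomorphic to a disc, so it is irreducible and has an injective parametrization $\nu$. Then $\gamma_e(t):=\nu^{-1}(\phi(te))$ is a germ of homeomorphism of $(\C,0)$. Let $g$ be a reduced equation of $\phi(\{\alpha=0\})$ on $\phi(B_0)$, where $B_0$ is a small ball centered at $0$.

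The winding number of $\alpha$ identifies $H_1(B_0\setminus\{\alpha=0\},\Z)$ with $\Z$. The winding number of $g\circ\phi$ is also surjective on this group, since $g$ has a simple zero somewhere. So they agree up to a sign $\epsilon$. Evaluating on a small circle of $\C e$ gives $\epsilon=\ord_0(g\circ\nu)\cdot\deg(\gamma_e)$. Hence $g\circ\nu$ has a simple zero. This shows that $\phi(\C e)$ and $\phi(\{\alpha=0\})$ are smooth and transverse at $\phi(0)$. It also shows that $\deg(\gamma_e)$ is independent of $e$, since any two lines are transverse to a common hyperplane.

\emph{Step 2: holonomy.} Complete $g$ to coordinates $(\zeta,g)$ centered at $\phi(0)$, with $\zeta_1,\dots,\zeta_{n-1}\in\cO(S')$. Choose $r<1$ such that $\{|\zeta|\leq r,|g|\leq r\}\subset\phi(B_0)$. For small $c$, the winding number of $\alpha\circ\phi^{-1}-c$ along the boundary of each vertical disc $\{\zeta\}\times\{|g|\leq r\}$ is $\pm1$. The inverse image of such a disc is a locally irreducible analytic curve, on which $\alpha$ is holomorphic. So the local degrees at the zeros of $\alpha\circ\phi^{-1}-c$ are nonzero and of the same sign, and there is exactly one zero in each disc. In the polydisc, the hypersurface $\phi(\{\alpha=c\})$ is therefore the graph of a holomorphic function $g_c(\zeta)$.

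For $c\neq0$, one has $0<|g_c|<1$. As in the theory of holomorphic motions, we apply Harnack's inequality to $u_c:=-\log|g_c|$, and get
$$|u_c(\zeta)-u_c(0)|\leq C\,|\zeta|\,u_c(\zeta)\quad\text{for }|\zeta|\leq r/2,$$
with $C$ independent of $c$. At the point $\phi(te)$, which lies on the graph of $g_{t\alpha(e)}$, transversality gives $|\zeta|=O(|g|)$. The right-hand side is then $O(|g|\log|g|^{-1})$, which tends to $0$ with $t$. Hence $|g(\phi(te))|/|g_{t\alpha(e)}(0)|\to1$, and $|\gamma_e(t)|/|g_{t\alpha(e)}(0)|$ has a finite nonzero limit. If $e$ and $e'$ are linearly independent, we may choose $\alpha$ with $\alpha(e)=\alpha(e')=1$. It follows that $|\gamma_e(t)/\gamma_{e'}(t)|$ has a finite nonzero limit as $t\to0$.

\emph{Step 3: conformality.} For $|\omega|=1$, set $\delta_t(\omega):=\log|\gamma_e(\omega t)/\gamma_e(t)|$. Applying Step 2 to the pairs $(e,e')$ and $(\omega e,e')$, we see that $\delta_t(\omega)$ converges as $t\to0$. The limit is a measurable homomorphism from the circle to $\R$, so it is zero.

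The convergence is uniform, by the usual argument for slowly varying functions. Indeed, given $\eta>0$, there exists $s>0$ such that the set of $\omega$ with $|\delta_t(\omega)|\leq\eta$ for all $0<|t|\leq s$ has normalized measure $>1/2$. Every $\omega$ is a product of two elements of this set, so $|\delta_t(\omega)|\leq2\eta$ for all $\omega$ and all $0<|t|\leq s$.

We have shown that the restriction of $\phi$ to any line of $B$ is a homeomorphism onto a smooth complex curve, whose circular dilatation is $1$ at every point. By Menshov's theorem (\cite{Men37}, see also \cite[IV, \S4]{LV73}), such a map is holomorphic or antiholomorphic, according to its degree. This degree is constant along each line, and is the same for all lines through a point by Step 1. It is therefore constant on $B$. So either $\phi$ or its conjugate is continuous and holomorphic on all lines of $B$, and hence is holomorphic.
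\end{proof}

\section{Isomorphisms of Galois groups}
\label{s5}

In this section, $S$ and $S'$ are connected normal Stein spaces of dimension $\geq2$, with meromorphic function fields $K$ and $K'$, except in Proposition \ref{optimal}.

\begin{lem}
\label{unique}
A field automorphism $\tau$ of $K$ that acts on $K^*/\ell$ by a scalar is the identity.
\end{lem}

\begin{proof}
By Lemma \ref{local}\,(i), $\tau$ preserves the valuation $\ord_P$ for every prime divisor $P$. So $f$ and $\tau(f)$ always have the same divisor. For $c\in\C$, the holomorphic function $\tau(c)$ either lies in $\Q(i)$ or omits all values in $\Q(i)$, and hence is constant. For $f\in\cO(S)$ and $p\in S$, the function $\tau(f-f(p))$ vanishes at $p$, so $\tau(f)(p)=\tau(f(p))$. Taking $f$ nonconstant shows that $\tau|_\C$ is holomorphic on some open set. Thus $\tau|_\C$ is the identity, and so is $\tau$.
\end{proof}

\begin{thm}
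\label{modl}
Let $\theta:K'^*/\ell\to K^*/\ell$ be a group isomorphism satisfying \eqref{compat}. Then $\theta=c\cdot\phi^*$ for a unique $c\in\F_\ell^*$ and a unique $\pm$biholomorphism $\phi:S\to S'$.
\end{thm}

\begin{proof}
Uniqueness follows from Lemma \ref{unique}. By Theorems \ref{points} and \ref{zariski}, after composing with the isomorphism induced by a $\pm$biholomorphism, we may assume that $S=S'$ and that $\ord_P\circ\,\theta=c_P\ord_P$ for all prime divisors $P$, with $c_P\in\F_\ell^*$.

We first show that $c_P$ is independent of $P$. Let $P_1$ and $P_2$ be smooth and transverse at a point $p\in S_\reg$, with equations $x$ and $y$ in the factorial ring $A_p$. Let $P_3$ be the prime divisor through $p$ with equation $x-y$, and write $c_i:=c_{P_i}$. Modulo $A_p^*$ and $\ell$-th powers,
$$\theta(x/y)=x^{c_1}y^{-c_2}\quad\text{and}\quad\theta(1-x/y)=(x-y)^{c_3}y^{-c_2}.$$
A monomial valuation for parameters $(x-y,y,\dots)$ gives commuting characters $\chi$ and $\psi$ that vanish on $A_p^*$, and take the values $(0,0,1)$ and $(1,1,0)$ on $(x,y,x-y)$. As $(x/y,1-x/y)=0$, condition \eqref{compat} yields $c_3(c_1-c_2)=0$, so $c_1=c_2$.

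Two divisors that are smooth at $p$ are transverse there to a common third one. So $c_P$ takes a single value $c(p)$ on all the prime divisors that are smooth at $p$. Two nearby points lie on a common affine hyperplane in local coordinates, so $c(p)$ is locally constant, and hence constant. After rescaling $\theta$, all the $c_P$ are equal to $1$.

For each $a\in K^*/\ell$, the class $\theta(a)/a$ now has trivial divisor mod $\ell$. It thus defines an unramified $\F_\ell$-covering of $S_\reg$. Its monodromy $\chi_\gamma(a)$ along a loop $\gamma$ is a character in $a$. Suppose that $\gamma$ is freely homotopic to a loop in the smooth locus of $P\cap S_\reg$, for a prime divisor $P$. The transpose of $\theta$ preserves $C(\ord_P)=D_{\ord_P}$. So if $D_{\ord_P}$ vanishes on $a$, it vanishes on $\theta(a)/a$. The covering is then trivial on a dense Zariski-open subset of $P$, and $\chi_\gamma(a)=0$. This shows that $\chi_\gamma\in D_{\ord_P}$.

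By Lemma \ref{loop}, this applies to two distinct prime divisors, so $\chi_\gamma=0$ by \eqref{approx}. As $\gamma$ was arbitrary, the class $\theta(a)/a$ has a meromorphic $\ell$-th root on $S_\reg$, and hence on $S$ by normality. Thus $\theta$ is the identity.
\end{proof}

The next theorem applies to algebraic closures, which gives Theorem \ref{main1}. It also applies to maximal solvable extensions and to maximal pro-$\ell$ extensions.

\begin{thm}
\label{galois}
Let $\Omega/K$ and $\Omega'/K'$ be Galois extensions, with groups $G$ and $G'$, such that all elements of $\Omega$ and of $\Omega'$ are $\ell$-th powers. Let $\sigma:G\to G'$ be an isomorphism of profinite groups. There is a unique field isomorphism $\tau:\Omega'\to\Omega$ with $\tau\circ\sigma(g)=g\circ\tau$ for all $g\in G$. It restricts to $\phi^*:K'\to K$ for a unique $\pm$biholomorphism $\phi:S\to S'$.
\end{thm}

\begin{proof}
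Let $N\subset G$ be an open normal subgroup. Let $L$ and $L'$ be the fixed fields of $N$ and $\sigma(N)$. By (C), they are the meromorphic function fields of connected normal Stein spaces $T$ and $T'$ of dimension $\geq2$. Since $H^1(\Omega,\F_\ell)=0$, one has $H^1(N,\F_\ell)=L^*/\ell$, and $H^2(N,\F_\ell)$ injects into $H^2(L,\F_\ell)$. The same holds for $L'$. So $\sigma$ induces an isomorphism $\theta_N:L'^*/\ell\to L^*/\ell$ satisfying \eqref{compat}. By Theorem \ref{modl}, $\theta_N$ is proportional to the map induced by a field isomorphism $\tau_N:L'\to L$ that comes from a $\pm$biholomorphism. As $\theta_N\circ\sigma(g)=g\circ\theta_N$, Lemma \ref{unique} shows that $\tau_N\circ\sigma(g)=g\circ\tau_N$.

Let $N_1\subset N$ be a smaller open normal subgroup, with fixed field $L_1$. By equivariance, $\tau_{N_1}$ maps $L'$ onto $L$. The automorphism $\tau_{N_1}\circ\tau_N^{-1}$ of $L$ is induced by a $\pm$biholomorphism $\psi$ of $T$, by Theorem \ref{modl} and Lemma \ref{unique}. It acts on $L^*/\ell$ by a scalar modulo the kernel of $L^*/\ell\to L_1^*/\ell$. This kernel is finite, so only countably many prime divisors appear in the divisors mod $\ell$ of its elements, and $\psi$ preserves all the others. Hence $\psi$ preserves all but countably many level sets of any $f\in\cO(T)$. By continuity $f\circ\psi=f$, so $\psi$ is the identity.

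The $\tau_N$ therefore glue to the required isomorphism $\tau$. Any other equivariant isomorphism induces $\theta_N$ up to a scalar for all $N$, and is equal to $\tau$ by Lemma \ref{unique}.
\end{proof}

We finally show that neither the hypothesis on the dimension nor the restriction to isomorphisms can be dropped. The first assertion below is a routine application of Riemann's existence theorem.

\begin{prop}
\label{optimal}
If $S$ is a connected open Riemann surface, then $G_S$ is a free profinite group of rank $2^{\aleph_0}$. Consequently, there is a continuous surjection from $G_{\C^2}$ onto the Galois group of the unit ball of $\C^2$, although all holomorphic or antiholomorphic maps from $\C^2$ to the ball are constant.
\end{prop}

\begin{proof}
As $\cM(S)$ has cardinality $2^{\aleph_0}$, the group $G_S$ has at most $2^{\aleph_0}$ open subgroups. By Chatzidakis's criterion \cite[\S25.1]{FJ08}, it suffices to find $2^{\aleph_0}$ surjective solutions to each finite embedding problem $G_S\twoheadrightarrow H\twoheadleftarrow\widetilde H$ with nontrivial kernel. The first map corresponds to a covering of $S\setminus Z$ for some closed discrete subset $Z$. The group $\pi_1(S\setminus Z)$ is free. If $Z_1\subset S\setminus Z$ is finite, then $\pi_1(S\setminus(Z\cup Z_1))$ is its free product with the free group on small loops around the points of $Z_1$. Lift $\pi_1(S\setminus Z)\to H$ to $\widetilde H$, and send these loops to the nontrivial elements of the kernel. We get a surjective solution whose branch locus outside $Z$ is $Z_1$. Varying $Z_1$ gives $2^{\aleph_0}$ solutions.

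The field $\cM(\C)$ is algebraically closed in $\cM(\C^2)$, by restriction to a general section of the projection $\C^2\to\C$. So $G_{\C^2}$ surjects onto $G_\C$, which surjects onto every profinite group of rank $\leq2^{\aleph_0}$.
\end{proof}

\end{document}
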